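\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\W}{\langle W|}
\newcommand{\V}{|V\rangle}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\cum}{\operatorname{cum}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Entropy and cutoff profile via the matrix Ansatz]
{Entropy and cutoff profile of the open symmetric exclusion process via the matrix Ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The symmetric exclusion process between two reservoirs of different densities is a basic
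model of a system out of equilibrium. In 2007, Derrida, Lebowitz and Speer predicted the
constant term in the Shannon entropy of its stationary measure. The process is also known to
have a cutoff, but the limit profile has been established only for equal densities.

We prove the entropy formula for all boundary rates, and we find the limit profile for all
positive boundary rates and all initial configurations. Both proofs rest on a recurrence that
comes from the relation $DE-ED=D+E$, the matrix Ansatz for alternative tableaux. As a special
case we obtain, up to $o(1)$, the entropy of the shape of a random alternative tableau.
\end{abstract}

\maketitle

\section{Introduction}

The open symmetric exclusion process is the following Markov chain on words
$\eta\in\{0,1\}^n$. Each pair of adjacent letters is exchanged at rate $1$. At rate $1/a$ the
first letter is replaced by a new Bernoulli variable of mean $\rho_-$, and at rate $1/b$ the
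last letter is replaced by one of mean $\rho_+$. Here $a,b>0$, and the densities
$\rho_\pm\in[0,1]$ are not both $0$ and not both $1$. We write $P_t$ for the transition matrix
and $\mu=\mu_n$ for the stationary measure, and we put
\begin{gather*}
 \Delta=\rho_--\rho_+,\qquad L=n+a+b-1,\qquad u_x=\frac{x+a-1}{L},\\
 \rho(u)=\rho_--\Delta u,\qquad \chi(u)=\rho(u)(1-\rho(u)).
\end{gather*}
Under $\mu$, the letter $\eta_x$ has mean $\rho_x=\rho(u_x)$ and variance $\chi_x=\chi(u_x)$.
Let $\nu=\nu_n$ be the product measure with the same means. When $\Delta\neq0$, the measure
$\mu$ has long-range correlations. Spohn \cite{Sp} found that its fluctuations are Gaussian in
the limit, with covariance operator
\begin{equation}\label{sigma}
 \Sigma=\chi-\Delta^2G=\chi^{1/2}(1-K)\chi^{1/2}\qquad\text{on } L^2[0,1],
\end{equation}
where $G$ has kernel $\min(u,v)-uv$ and $K=\Delta^2\chi^{-1/2}G\chi^{-1/2}$.

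\bigskip

Let $\mathcal S$ denote the Shannon entropy. Bahadoran \cite{Ba} proved that
$\mathcal S(\mu_n)-\mathcal S(\nu_n)=o(n)$. From a formal expansion in truncated correlations,
Derrida, Lebowitz and Speer \cite{DLS} predicted that
\begin{equation}\label{dls}
 \lim_{n\to\infty}\big(\mathcal S(\mu_n)-\mathcal S(\nu_n)\big)
 =\tfrac12\big(\tr K+\log\det(1-K)\big).
\end{equation}
The closest rigorous result we know is due to Bodineau and Dagallier \cite{BD}. Building on
\cite{JM}, they approximate $\mu_n$ in relative entropy by a quadratic tilt of $\nu_n$ when the
two densities are close enough.

A second question concerns the convergence of $P_t$ to $\mu$. Gantert, Nestoridi and Schmid
\cite{GNS} conjectured a cutoff at time $n^2\log n/(2\pi^2)$. For equal densities, Salez
\cite{Sa} characterized cutoff on arbitrary graphs, and Gon\c calves, Jara, Marinho and Menezes
\cite{GJMM} obtained the limit profile from smooth product initial measures. For different
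densities, Tran \cite{Tr} proved cutoff with a window of order $n^2$. Without reservoirs, the
profile was found by Lacoin \cite{La} on the circle; see Chen \cite{Ch26} for tori. An earlier
preprint \cite{Ch21} proposes to obtain profiles, also with reservoirs, from the limit of the
fluctuation field. But the convergence in law of this field gives only a lower bound on the
distance, and to our knowledge no matching upper bound has been proved when $\Delta\ne0$. We
will show that for $0<\rho_\pm<1$,
\begin{equation}\label{profile}
 \lim_{n\to\infty}\ \max_\eta\big\|P_{t_n(s)}(\eta,\cdot)-\mu_n\big\|_{\rm TV}
 =\erf\Big(\frac{1+|1-\rho_--\rho_+|}{2\pi}\,
   \langle\phi,\Sigma^{-1}\phi\rangle^{1/2}\,e^{-s}\Big),
\end{equation}
where $t_n(s)=\frac{n^2}{\pi^2}\big(\frac12\log n+s\big)$ and $\phi(u)=\sqrt2\sin\pi u$.

\bigskip

Our purpose is to prove \eqref{dls} and \eqref{profile}. The method is the matrix Ansatz of
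\cite{DEHP}, in the form used by Josuat-Verg\`es \cite{JV} for the generalized Dumont-Foata
polynomials. There, extra parameters are absorbed into combinations of two bidiagonal matrices
with $DE-ED=D+E$. We absorb the two densities in the same way, and the commutation relation then
tells us how the probability of a word changes when one letter is inserted. This gives $L^2$
bounds on $\mu/\nu$ and on $P_t(\eta,\cdot)/\mu$ with no smallness assumption on $\Delta$. A
compactness argument turns these bounds into limit theorems.

\bigskip

Section~\ref{ansatz} recalls the matrix Ansatz and some known consequences. The insertion
recurrence is in Section~\ref{ins}, and Section~\ref{ltwo} uses it to bound the distance to
stationarity at all times. We prove \eqref{dls} in Section~\ref{ent} and \eqref{profile} in
Section~\ref{prof}.

\section{The matrix Ansatz}\label{ansatz}

We write $\mu[f]$ for an expectation and $\|\cdot\|$ for the norm of $L^2(\nu)$. The Bernoulli
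law of mean $\rho$ is $B_\rho$, and $B_\pm=B_{\rho_\pm}$. Unless we say otherwise, the
parameters $a,b,\rho_\pm$ are fixed, and $c,C$ are positive constants that may depend on them
but not on $n$.

Let $D$ and $E$ be the $\mathbb N\times\mathbb N$ matrices whose non-zero entries are
\[
 D_{i,i}=b+i,\qquad D_{i,i+1}=i+1,\qquad E_{i,i}=a+i,\qquad E_{i+1,i}=a+b+i\qquad(i\ge0),
\]
and let $\W=(1,0,0,\dots)$, with transpose $\V$. With $U=D+E$ we have, as in \cite{JV},
\begin{equation}\label{rel}
 DE-ED=U,\qquad \W E=a\W,\qquad D\V=b\V.
\end{equation}

\begin{defn}
For $i\in\{0,1\}$, let $X_i=B_-(i)D+B_+(i)E$. Thus $X_0+X_1=U$.
\end{defn}

\begin{prop}[\cite{DEHP}]\label{dehp}
Whenever \eqref{rel} holds, the weights $\W X_{w_1}\cdots X_{w_n}\V$ are proportional to
$\mu_n(w)$.
\end{prop}

Indeed, the relations required in \cite{DEHP} follow from $X_1X_0-X_0X_1=\Delta U$,
$\rho_-X_0-(1-\rho_-)X_1=\Delta E$ and $(1-\rho_+)X_1-\rho_+X_0=\Delta D$. If $a=b=1$ and
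$(\rho_-,\rho_+)=(1,0)$, the weight of $w$ is the number of alternative tableaux of shape $w$
\cite{CW,JV}. It is also the number of permutations of $n+1$ elements whose excedance set has
indicator $w$ \cite{ES}.

From $DU=U(D+1)$ and $UE=(E+1)U$ we get
\begin{equation}\label{shift}
 DU^k\V=(b+k)U^k\V,\qquad \W U^kE=(a+k)\W U^k.
\end{equation}
This has three consequences. First, $Z_n=\W U^n\V$ satisfies $Z_n=LZ_{n-1}$. Second, we have a
\emph{restriction property}: the marginal of $\mu_n$ on an interval $[x,y]$ is the stationary
measure of that interval, with parameters $a+x-1$ and $b+n-y$ in place of $a$ and $b$. The
numbers $L$ and $u_z$ are unchanged by this operation. Third, since $X_1=\rho_+U+\Delta D$, we
have for $x_1<\dots<x_k$ and $v_i=1-u_{x_i}$:
\begin{equation}\label{corr}
 \mu\Big[\prod_{i=1}^k(\eta_{x_i}-\rho_+)\Big]=\Delta^k\prod_{i=1}^k\frac{v_i-(k-i)/L}{1-(k-i)/L}.
\end{equation}
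In particular,
\begin{equation}\label{cov}
 \operatorname{Cov}_\mu(\eta_x,\eta_y)=-\Delta^2\,\frac{u_x(1-u_y)}{L-1}\qquad(x<y).
\end{equation}

\begin{defn}
The \emph{fluctuation field} $Y_n$ is the family of variables
\[
 Y_n(J)=n^{-1/2}\sum_{x/n\in J}(\eta_x-\rho_x),
\]
indexed by the dyadic intervals $J\subset(0,1]$. Its values lie in a countable product of copies
of $\mathbb R$. On this space, let $\Q_0$ and $\Q$ be the centered Gaussian laws with
covariances $\langle1_J,\chi1_{J'}\rangle$ and $\langle1_J,\Sigma1_{J'}\rangle$.
\end{defn}

Under $\nu_n$, the law of $Y_n$ tends to $\Q_0$. The next lemma is essentially known
\cite{Sp,DLS,Fe}. We include a proof, close to that of F\'eray \cite{Fe}, to cover all rates.

\begin{lem}\label{clt}
Under $\mu_n$, the law of $Y_n$ tends to $\Q$.
\end{lem}

\begin{proof}
The covariances converge by \eqref{cov}. We claim that a joint cumulant of letters involving $r$
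distinct sites is $O(n^{1-r})$. It follows that the cumulants of order $k$ of $Y_n$ are
$O(n^{1-k/2})$, which suffices.

Take first $r\ge2$ distinct sites, and view $\eps=1/L$ and the $v_i>0$ as independent variables.
By Newton's interpolation formula,
$\log\frac{1-\eps m/v_i}{1-\eps m}=\sum_{j\ge1}\binom mj\gamma_{i,j}$ with
$\gamma_{i,j}=O(\eps^j)$. So the moment \eqref{corr} of the sites indexed by a subset $T$ is
\[
 \prod_{i\in T}\Delta v_i\prod_{S\subset T,\ |S|\ge2}(1+w_S),\qquad
 w_S=\exp(\gamma_{\min S,|S|-1})-1=O(\eps^{|S|-1}).
\]
Hence the cumulant is $\prod_i\Delta v_i$ times the sum of $\prod w_S$ over the connected
hypergraphs on $r$ vertices, and it vanishes to order $r-1$ at $\eps=0$. The bound is uniform in
$v_i\in[0,1]$, because the cumulant is a polynomial in the $v_i$ whose coefficients are rational
in $\eps$. The case of repeated sites follows by induction on the order. Indeed, since
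$\eta_x^2=\eta_x$, we have for any list $R$ of letters
\[
 \cum(\eta_x,\eta_x,R)=\cum(\eta_x,R)-\sum_{R_1\sqcup R_2=R}\cum(\eta_x,R_1)\cum(\eta_x,R_2).
 \qedhere
\]
\end{proof}

\section{Inserting a letter}\label{ins}

Let $w$ be a word of length $n-1$. We denote by $w^{x,i}$ the word of length $n$ obtained by
inserting the letter $i$ so that it occupies position $x$. We denote by $\mu_{n-1}^y(w)$ the
probability, under $\mu_{n-1}$, of agreeing with $w$ at all positions other than $y$. The
following identity is a relative of Liggett's recursion \cite{Li}. Its useful feature is that
all terms are non-negative.

\begin{prop}\label{rec}
For $1\le x\le n$ and $i\in\{0,1\}$, we have
\begin{align*}
 L\,\mu_n(w^{x,i})={}&B_+(i)\Big(a\,\mu_{n-1}(w)+\sum_{y<x}B_-(w_y)\,\mu^y_{n-1}(w)\Big)\\
 &+B_-(i)\Big(b\,\mu_{n-1}(w)+\sum_{y\ge x}B_+(w_y)\,\mu^y_{n-1}(w)\Big).
\end{align*}
\end{prop}

\begin{proof}
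The inserted factor is $B_+(i)E+B_-(i)D$. Move this $E$ to the left end and this $D$ to the
right end, using $X_jE-EX_j=B_-(j)U$ and $DX_j-X_jD=B_+(j)U$. Then divide by $Z_{n-1}$.
\end{proof}

\begin{cor}\label{ratio}
Suppose $|2\rho_\pm-1|\le\delta<1$, and let $\kappa=\frac{1+\delta}{1-\delta}$. For all $w,x,i$,
\[
 \kappa^{-2}\le\frac{2\mu_n(w^{x,i})}{\mu_{n-1}(w)}\le\kappa^2.
\]
\end{cor}

\begin{proof}
Since $D$ and $E$ have non-negative entries, $\mu_{n-1}(w)/\mu^y_{n-1}(w)$ is a convex
combination of $B_-(w_y)$ and $B_+(w_y)$. So each term of the two sums in
Proposition~\ref{rec} lies between $\kappa^{-1}\mu_{n-1}(w)$ and $\kappa\,\mu_{n-1}(w)$. We
conclude with $\kappa^{-1}\le2B_\pm(i)\le\kappa$ and $a+b+(n-1)=L$.
\end{proof}

A second consequence concerns the density $p_n=\mu_n/\nu_n$. For a function $g$ of words, let
$\nabla_xg$ be its increment when the letter at $x$ is flipped, and $\nabla_{x,y}g$ its
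increment when the letters at $x$ and $y$ are exchanged.

\begin{prop}\label{pbound}
If $0<\rho_\pm<1$, then $\sup_n\|p_n\|<\infty$.
\end{prop}

\begin{proof}
For $x=1$, Proposition~\ref{rec} says that $\mu_n=\mu_{n-1}M$ for the following Markov kernel.
\begin{itemize}
\item With probability $a/L$, prepend a letter of law $B_+$.
\item With probability $b/L$, prepend a letter of law $B_-$.
\item With probability $1/L$ for each $y$, redraw the $y$th letter with law $B_+$, then prepend
a letter of law $B_-$.
\end{itemize}
We first compare $m=\nu_{n-1}M$ with $\nu_n$. Let $\rho'_y$ be the means under $\nu_{n-1}$, and
put
\[
 z_y=\frac1L\Big(\frac{B_+(w_y)}{B_{\rho'_y}(w_y)}-1\Big)=O(1/n),\qquad z=\sum_yz_y=O(1).
\]
Since $L\rho_1=a\rho_++(L-a)\rho_-$ and $\rho_{y+1}=\rho'_y+(\rho_+-\rho'_y)/L$, we have
\[
 m(iw)=\nu_{n-1}(w)\big(B_{\rho_1}(i)+B_-(i)z\big),\qquad
 \nu_n(iw)=\nu_{n-1}(w)B_{\rho_1}(i)\prod_y(1+z_y).
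\]
Now $B_-(i)=B_{\rho_1}(i)+O(1/n)$, $\prod(1+z_y)=e^{z+O(1/n)}$ and $1+z\le e^z$. Therefore
$m\le(1+C/n)\nu_n$.

Draw $w'$ from $\nu_{n-1}$, and then $iw$ from $M(w',\cdot)$. Given $iw$, the variable
$p_{n-1}(w')$ has mean $\mu_n(iw)/m(iw)$. Let $v(iw)$ be its variance. We obtain
\[
 \|p_n\|^2\le\Big(1+\frac Cn\Big)\sum_{i,w}\frac{\mu_n(iw)^2}{m(iw)}
 =\Big(1+\frac Cn\Big)\Big(\|p_{n-1}\|^2-\sum_{i,w}m(iw)v(iw)\Big).
\]
We have $M(w,iw)\ge c$, and $M(w',iw)\ge c/n$ when $w'$ differs from $w$ in one letter. Also
$m(iw)\le C\nu_{n-1}(w)$. Write the variance as a sum over pairs of values of $w'$, and keep
only the pairs that contain $w$. This gives
\[
 \sum_{i,w}m(iw)v(iw)\ge\frac cn\sum_y\|\nabla_yp_{n-1}\|^2.
\]
Let $p=p_{n-1}$. We apply the logarithmic Sobolev inequality for product measures \cite{DSC},
and then Jensen's inequality for the probability measure $p\,\nu_{n-1}$:
\[
 \sum_y\|\nabla_yp\|^2\ge c\,\nu_{n-1}\Big[p^2\log\frac{p^2}{\|p\|^2}\Big]
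 \ge c\,\|p\|^2\log\|p\|^2.
\]
So $\ell_n=\log\|p_n\|^2$ satisfies $\ell_n\le(1-c/n)\ell_{n-1}+C/n$ for large $n$, and it is
bounded.
\end{proof}

\section{An upper bound on the distance to stationarity}\label{ltwo}

Let $\Lambda$ be the symmetric $n\times n$ matrix of the quadratic form
\begin{equation}\label{form}
 \frac{F_1^2}a+\sum_{x=1}^{n-1}(F_{x+1}-F_x)^2+\frac{F_n^2}b,
\end{equation}
and let $\lambda_n$ be its least eigenvalue. For equal densities, a bound of the following kind
was proved by Salez \cite{Sa}, using negative dependence.

\begin{thm}\label{chi}
Suppose $0<\rho_\pm<1$. There is a constant $C$, depending only on $\rho_\pm$, such that for all
$n,a,b,t$ and every initial word $\eta$, the density $f_t=P_t(\eta,\cdot)/\mu$ satisfies
\[
 \mu[f_t^2]\le\exp\big(Cne^{-2\lambda_nt}\big).
\]
\end{thm}

The idea is to observe the process through a noise that fades as time passes, in the spirit of
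Gross's proof of hypercontractivity \cite{Gr}. This requires a comparison of two Dirichlet
forms. Let $\mathcal L$ be the generator of the process, and let $\mathcal R$ be the generator
that flips each letter at rate $1/2$. We set
\[
 \mathcal E(f)=\frac12\sum_{\eta,\eta'}\mu(\eta)\mathcal L(\eta,\eta')\big(f(\eta')-f(\eta)\big)^2,
\]
and we define $\mathcal G(f)$ by the same formula with $\mathcal R$ in place of $\mathcal L$.

\begin{lem}\label{compare}
With $\kappa$ as in Corollary~\ref{ratio}, we have
$\mathcal E(f)\ge\kappa^{-4}\lambda_n\,\mathcal G(f)$ for all $f$.
\end{lem}

\begin{proof}
For $w$ of length $n-1$, let $F_x(w)=f(w^{x,1})-f(w^{x,0})$. By Corollary~\ref{ratio},
\[
 \mathcal G(f)=\frac14\sum_{x,w}\big(\mu_n(w^{x,0})+\mu_n(w^{x,1})\big)F_x(w)^2
 \le\frac{\kappa^2}4\,\mu_{n-1}\Big[\sum_xF_x^2\Big].
\]
Write $w=w'jw''$ with $w'$ of length $x-1$. For both values of the letter $j$,
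\[
 F_{x+1}(w)-F_x(w)=f(w'01w'')-f(w'10w'').
\]
The same corollary gives
\[
 \mu_n(w'10w'')+\mu_n(w'01w'')\ge\frac1{2\kappa^2}\big(\mu_{n-1}(w'0w'')+\mu_{n-1}(w'1w'')\big).
\]
So the exchange of $x$ and $x+1$ contributes at least
$\frac1{4\kappa^2}\mu_{n-1}[(F_{x+1}-F_x)^2]$ to $\mathcal E(f)$. The left reservoir contributes
\[
 \frac1{2a}\sum_w\big(\rho_-\mu_n(0w)+(1-\rho_-)\mu_n(1w)\big)F_1(w)^2
 \ge\frac1{4\kappa^2}\,\mu_{n-1}[F_1^2/a],
\]
and similarly on the right. For each $w$, the form \eqref{form} is at least
$\lambda_n\sum_xF_x^2$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chi}]
For $0<\theta\le1$, let $N_\theta=\exp(-\mathcal R\log\theta)$. This kernel keeps each letter
with probability $\theta$ and otherwise replaces it by a fair coin. Let $\mathcal L_\theta$ be
the generator with reservoir densities $\frac12+\theta(\rho_\pm-\frac12)$. Exchanges commute
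with $N_\theta$. Drawing a letter and then applying the noise has the same effect as applying
the noise and then drawing the letter with the modified density. Hence
$\mathcal LN_\theta=N_\theta\mathcal L_\theta$, and $\mu N_\theta$ is the stationary measure of
$\mathcal L_\theta$.

Let $\delta=\max|2\rho_\pm-1|$ and $\kappa(\theta)=\frac{1+\delta\theta}{1-\delta\theta}$. Fix
$t$, and define $\theta=\theta(\tau)$ on $[0,t]$ by
\[
 \dot\theta=\lambda_n\,\theta\,\kappa(\theta)^{-4},\qquad\theta(t)=1.
\]
The measures $m=P_\tau(\eta,\cdot)N_{\theta}$ and $m_*=\mu N_{\theta}$ solve the same equation
$\dot m=m\mathcal A$, where $\mathcal A=\mathcal L_\theta-(\dot\theta/\theta)\mathcal R$ has
zero row sums. With $f=m/m_*$, it follows that
\begin{equation}\label{deriv}
 \frac{d}{d\tau}\,m_*[f^2]
 =-\sum_{\zeta,\zeta'}m_*(\zeta)\mathcal A(\zeta,\zeta')\big(f(\zeta')-f(\zeta)\big)^2 .
\end{equation}
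This is non-positive by Lemma~\ref{compare}, applied to $\mathcal L_\theta$.

Let $\theta_0=\theta(0)$. Comparing the times $t$ and $0$, and using the convexity of
$x\mapsto1/x$, we get
\[
 \mu[f_t^2]\le\sum_\zeta\frac{N_{\theta_0}(\eta,\zeta)^2}{\mu N_{\theta_0}(\zeta)}
 \le\sum_\xi\mu(\xi)\sum_\zeta\frac{N_{\theta_0}(\eta,\zeta)^2}{N_{\theta_0}(\xi,\zeta)}
 \le\Big(1+\frac{4\theta_0^2}{1-\theta_0^2}\Big)^n,
\]
since the inner sum factorizes over the sites. As $\kappa(\theta)=1+O(\theta)$, we have
\[
 \lambda_nt=\int_{\theta_0}^1\kappa(\theta)^4\,\frac{d\theta}\theta\le\log\frac1{\theta_0}+C.
\]
Thus $\theta_0\le Ce^{-\lambda_nt}$, which settles the case $\theta_0\le1/2$. If $\theta_0>1/2$,
then $e^{-\lambda_nt}\ge c$, and it suffices to note that
$\mu[f_t^2]\le1/\min\mu\le(\frac2{1-\delta})^n$.
\end{proof}

\section{The entropy formula}\label{ent}

\begin{thm}\label{entropy}
Formula \eqref{dls} holds for all $a,b>0$ and all densities $\rho_\pm\in[0,1]$ that are not both
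$0$ and not both $1$.
\end{thm}

Let us first check that the right-hand side makes sense. Let $K_0$ be the operator $K$ for the
densities $(1,0)$. It is positive, with trace $1$. The operator $-u(1-u)\frac{d^2}{du^2}$ is
triangular on the polynomials vanishing at $0$ and $1$, with eigenvalues $j(j+1)$ for $j\ge1$.
So each $\frac1{j(j+1)}$ is an eigenvalue of $K_0$, and these exhaust the trace. In general we
have
\begin{equation}\label{chilow}
 \chi(u)\ge\Delta^2u(1-u),
\end{equation}
so $K=hK_0h$ for the function $h=(\Delta^2u(1-u)/\chi)^{1/2}\le1$. Therefore $K$ is of trace
class, with spectrum in $[0,\frac12]$. By dominated convergence it depends continuously on
$\rho_\pm$ in trace norm, so the right-hand side of \eqref{dls} is continuous too.

Since $\mu$ and $\nu$ have the same one-site marginals,
$\mathcal S(\nu_n)-\mathcal S(\mu_n)$ is the relative entropy $\nu[p_n\log p_n]$. To find its
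limit we need three lemmas. They show that $p=p_n$ is asymptotically a function of $Y_n$. The
first one is the usual entropy production computation \cite{Ya,JM}, with the error term
evaluated exactly. Let $d(\cdot\,|\,\cdot)$ be the relative entropy between two Bernoulli laws
with given means, and put
\[
 \Ent_x=\mu\Big[d\big(\mu(\eta_x=1\mid\eta_y,\ y\ne x)\,\big|\,\rho_x\big)\Big].
\]
When $\chi_x$ is bounded below, $\Ent_x$ and $\|\nabla_x\sqrt p\|^2$ are within constant factors
of each other. The reason is that, on a two-point space, the entropy of a function is comparable
to the variance of its square root.

\begin{lem}\label{prod}
For all values of the parameters,
\[
 \frac{\Ent_1}a+\sum_{x=1}^{n-1}\|\nabla_{x,x+1}\sqrt p\|^2+\frac{\Ent_n}b
 \le\frac{\Delta^4}{L^2(L-1)}\sum_{x=1}^{n-1}\frac{u_x(1-u_{x+1})}{\chi_x\chi_{x+1}}.
\]
\end{lem}

\begin{proof}
Let $\Psi(r,s)=r\log(r/s)-r+s$, so that $\Psi(r,s)\ge(\sqrt r-\sqrt s)^2$. The identity
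$\mu[\mathcal L\log p]=0$ can be written
\begin{equation}\label{psi}
 \sum_{\eta\ne\eta'}\nu(\eta)\mathcal L(\eta,\eta')\Psi\big(p(\eta),p(\eta')\big)=\nu[\mathcal Lp].
\end{equation}
Put $\omega_x=(\eta_x-\rho_x)/\chi_x$ and $j=\Delta/L$. The exchange of $x$ and $x+1$
contributes $(1-j\omega_x)(1+j\omega_{x+1})-1$ to the function $\nu\mathcal L/\nu$, and the
reservoirs contribute $j\omega_1$ and $-j\omega_n$. The linear terms cancel, so
$\nu[\mathcal Lp]=-j^2\sum_x\mu[\omega_x\omega_{x+1}]$. By \eqref{cov}, this is the right-hand
side of the lemma.

On the left of \eqref{psi}, the exchanges give at least $\sum_x\|\nabla_{x,x+1}\sqrt p\|^2$. For
the left reservoir, fix $\eta_2,\dots,\eta_n$, and let $r_0,r_1$ be the two values of $p$. The
contribution is
\[
 \frac1a\Big(\rho_-(1-\rho_1)\Psi(r_0,r_1)+(1-\rho_-)\rho_1\Psi(r_1,r_0)\Big)
 \ge\frac1a\min_s\Big((1-\rho_1)\Psi(r_0,s)+\rho_1\Psi(r_1,s)\Big),
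\]
as one sees by averaging the choices $s=r_1$ and $s=r_0$. The minimum is reached at
$s=(1-\rho_1)r_0+\rho_1r_1$, and its $\nu$-average is $\Ent_1$. The right reservoir is treated
in the same way.
\end{proof}

\begin{lem}\label{path}
Let $I\subset[1,n]$ be an interval on which $\chi_x\ge c$. Let $g$ be a function of the letters
in $I$ such that
\begin{equation}\label{reg}
 \sum_{x,x+1\in I}\|\nabla_{x,x+1}g\|^2\le\frac C{n^2},\qquad\|\nabla_{\min I}\,g\|^2\le\frac Cn.
\end{equation}
Then $\|\nabla_{x,y}g\|^2\le C'|x-y|/n^2$ and $\|\nabla_xg\|^2\le C'/n$ for all $x,y\in I$.
\end{lem}

\begin{proof}
To exchange $x<y$, move the first letter to position $y$ and then the second one to position
$x$, by adjacent exchanges. Each pair $z,z+1$ is used at most twice. At every stage, all letters
but two are within one step of their initial position. Since $\rho_{z+1}-\rho_z=O(1/n)$, the
$\nu$-weight of the word changes by a bounded factor. Hence
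$\|\nabla_{x,y}g\|\le C\sum_{x\le z<y}\|\nabla_{z,z+1}g\|$, and the Cauchy-Schwarz inequality
gives the first bound. For the second, write the flip at $x$ as the flip at $\min I$ conjugated
by an exchange.
\end{proof}

The third lemma is a discrete analog of Rellich's compactness theorem.

\begin{lem}\label{compact}
Suppose $0<\rho_\pm<1$. Let $(g_n)$ satisfy $\|g_n\|\le C$ and \eqref{reg} with $I=[1,n]$. Then
every subsequence has a further subsequence along which $(g_n,Y_n)$, under $\nu_n$, converges in
law to $(\Phi(Y),Y)$, where $Y$ has law $\Q_0$ and $\Phi$ is measurable. The same holds jointly
for two such sequences.
\end{lem}

\begin{proof}
Expand $g=g_n$ as $\sum_S\hat g(S)\prod_{x\in S}(\eta_x-\rho_x)$. By orthogonality and
Lemma~\ref{path},
\[
 \sum_S|S|\,\hat g(S)^2\prod_{x\in S}\chi_x=\sum_x\chi_x\|\nabla_xg\|^2\le C.
\]
So the terms with $|S|>k_0$ have total squared norm at most $C/k_0$.

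Fix $1\le k\le k_0$. Define $h$ on $[1,n]^k$ by $h(x_1,\dots,x_k)=\hat g(\{x_1,\dots,x_k\})$ if
the $x_i$ are distinct, and $h=0$ otherwise. Then $\sum h^2\le C_k$. For $x\ne y$, the
difference between the values of $g$ at $(\eta_x,\eta_y)=(1,0)$ and at $(0,1)$ has the
coefficients
\[
 \hat g(T\cup\{x\})-\hat g(T\cup\{y\})+(\rho_x-\rho_y)\,\hat g(T\cup\{x,y\}),\qquad x,y\notin T.
\]
It follows that
\begin{equation}\label{equi}
 \sum_{\mathbf z\in[1,n]^{k-1}}\big(h(x,\mathbf z)-h(y,\mathbf z)\big)^2
 \le C_k\|\nabla_{x,y}g\|^2+C_k\sum_{S\ni x,y,\ |S|\le k+1}\hat g(S)^2,
\end{equation}
where the last sum also accounts for the $\mathbf z$ that contain $x$ or $y$. This last sum,
added over all pairs $x\ne y$, is at most $C_k$.

Cut $[1,n]$ into $m$ blocks, according to the dyadic intervals of length $1/m$. Let $\Pi_i$ be
the orthogonal projection that averages the $i$th variable over its block. Average \eqref{equi}
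over $y$ in the block of $x$, sum over $x$, and use Lemma~\ref{path}. This gives
$\sum(h-\Pi_1h)^2\le C_k(1/m+m/n)$. Since $h$ is symmetric, the same bound holds for
$h-\Pi_1\cdots\Pi_kh$, with a larger $C_k$. The function $n^{k/2}\Pi_1\cdots\Pi_kh$ is constant
on products of blocks and is bounded uniformly in $n$, so its $m^k$ values converge along a
subsequence.

Choose $k_0$ large, and then $m$ large. Along a subsequence, and up to an arbitrarily small
error in $L^2(\nu)$, the function $g_n$ is then a fixed polynomial in the elementary symmetric
functions of the families $\big(n^{-1/2}(\eta_x-\rho_x)\big)_{x/n\in J}$. By Newton's
identities, it is a fixed polynomial in their power sums. The first power sum is $Y_n(J)$, the
second tends to $\int_J\chi$ in probability, and the others tend to $0$.

By a diagonal extraction we obtain polynomials $\Phi_j$, each in finitely many variables, such
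that
\[
 \limsup_n\nu\big[\min(1,|g_n-\Phi_j(Y_n)|)\big]\le2^{-j}.
\]
Thus $\Phi_j(Y)$ is a Cauchy sequence in probability, and its limit $\Phi(Y)$ has the required
property. Two sequences can be approximated along a common subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{entropy}]
\emph{Case 1: $0<\rho_\pm<1$.} The right-hand side in Lemma~\ref{prod} is $O(n^{-2})$, so
$\sqrt{p_n}$ satisfies \eqref{reg}. By Lemma~\ref{compact}, $(p_n,Y_n)$ tends to some
$(\Phi(Y),Y)$ along subsequences. By Proposition~\ref{pbound}, both $p_n$ and $p_n\log p_n$ are
uniformly integrable. The first fact and Lemma~\ref{clt} force $\Phi=d\Q/d\Q_0$. The second
shows that $\nu[p_n\log p_n]$ tends to the relative entropy of $\Q$ with respect to $\Q_0$. If
$k_1,k_2,\dots$ are the eigenvalues of $K$, this relative entropy is
$-\frac12\sum_j(k_j+\log(1-k_j))$ by \eqref{sigma}. This proves \eqref{dls}.

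\medskip

\emph{Case 2: one density is $0$ or $1$.} Then $\Delta\ne0$. Let $H_I(\theta)$ be the relative
entropy of $\mu N_\theta$ with respect to $\nu N_\theta$, both restricted to an interval $I$. We
omit $I$ when $I=[1,n]$. For $\theta<1$, Case~1 gives the limit of $H(\theta)$. Moreover
$H(\theta)\le H(1)$, and the right-hand side of \eqref{dls} is continuous. So it is enough to
prove
\begin{equation}\label{cont}
 \lim_{\theta\to1}\limsup_{n\to\infty}\big(H(1)-H(\theta)\big)=0.
\end{equation}

By the restriction property, Lemma~\ref{prod} applies to the marginal of $\mu$ on
$I_k=[k,n+1-k]$, with parameters $a+k-1$ and $b+k-1$. By \eqref{chilow}, its right-hand side is
then at most
\begin{equation}\label{window}
 \frac1{L^2(L-1)}\sum_{x=k}^{n-k}\frac1{(1-u_x)u_{x+1}}\le\frac C{n^2}\log\frac{2n}k.
\end{equation}
By the chain rule and convexity, $H_{I_k}(1)-H_{I_{k+1}}(1)$ is at most the sum of the
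quantities $\Ent_x$ of this marginal at the two ends of $I_k$. So it is at most
$Ckn^{-2}\log(2n/k)\le C/n$. For small $\eps>0$ and $I=I_{\lceil\eps n\rceil}$, we conclude that
$H(1)-H_I(1)\le C\eps$.

On $I$, the $\chi_x$ are bounded below in terms of $\eps$. By \eqref{window}, the square root of
the density of the marginal satisfies \eqref{reg}. So Lemma~\ref{path} gives
$\sum_{x\in I}\Ent_x\le C_\eps$ for this marginal.

The function $d(r|\rho)/(r-\rho)^2$ extends to a positive continuous function on
$[0,1]\times(0,1)$. Therefore, writing $r^\theta=\frac12+\theta(r-\frac12)$, we have
\[
 d(r|\rho_x)-d(r^\theta|\rho_x^\theta)\le o_\eps(\theta)\,d(r|\rho_x)\qquad(r\in[0,1],\ x\in I),
\]
where $o_\eps(\theta)$ does not depend on $n$ and tends to $0$ as $\theta\to1$. Apply the noise
to the sites of $I$ one at a time. By the chain rule, the step at $x$ lowers the relative
entropy by the mean of the left-hand side, where $r$ is the conditional mean of $\eta_x$ given
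the current values of the other letters. By Jensen's inequality, the noise already applied to
these letters can only decrease the mean of $d(r|\rho_x)$. Hence
$H_I(1)-H_I(\theta)\le C_\eps o_\eps(\theta)$.

As $H_I(\theta)\le H(\theta)$, we get $H(1)-H(\theta)\le C\eps+C_\eps o_\eps(\theta)$. This
proves \eqref{cont}.
\end{proof}

\begin{cor}
The shape of a uniformly random alternative tableau with $n$ boundary steps, or equivalently the
excedance set of a uniformly random permutation of $n+1$ elements, has Shannon entropy
\[
 \frac n2+1+\frac12\log\Big(-\frac1\pi\cos\frac{\pi\sqrt5}2\Big)+o(1)=\frac n2+0.392\ldots+o(1).
\]
\end{cor}

\begin{proof}
Here $K=K_0$, so $\tr K=1$. By the reflection formula for the Gamma function,
\[
 \det(1-K)=\prod_{j\ge1}\Big(1-\frac1{j(j+1)}\Big)
 =\frac1{\Gamma(\frac{3+\sqrt5}2)\,\Gamma(\frac{3-\sqrt5}2)}=-\frac1\pi\cos\frac{\pi\sqrt5}2.
\]
By the Euler-Maclaurin formula,
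$\mathcal S(\nu_n)=-2\sum_{x=1}^n\frac x{n+1}\log\frac x{n+1}=\frac{n+1}2+o(1)$.
\end{proof}

\section{The cutoff profile}\label{prof}

We now find the profile from an arbitrary sequence of initial words. It depends on them only
through one Fourier coefficient.

\begin{thm}\label{main}
Suppose $0<\rho_\pm<1$. Let $\eta=\eta^{(n)}$ be initial words such that
$\frac1n\sum_x\phi(x/n)(\eta_x-\rho_x)$ tends to a limit $A$. For $s\in\mathbb R$, put
\[
 \sigma(s)=|A|\,e^{-s}\,\langle\phi,\Sigma^{-1}\phi\rangle^{1/2}.
\]
Then the total variation distance from $P_{t_n(s)}(\eta,\cdot)$ to $\mu_n$ tends to
$\erf(\sigma(s)/\sqrt8)$, and the relative entropy tends to $\sigma(s)^2/2$. In particular,
\eqref{profile} holds.
\end{thm}

We begin with the fluctuation field. Let $\Q^s$ be the translate of $\Q$ with means
$Ae^{-s}\int_J\phi$.

\begin{lem}\label{cltt}
If $s_n\to s$, the law of $Y_n$ under $P_{t_n(s_n)}(\eta,\cdot)$ tends to $\Q^s$.
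\end{lem}

\begin{proof}
The low eigenvalues of $\Lambda$ have the form $2-2\cos k$, with eigenvectors
$\sin(kx+\varphi)$. The boundary conditions give $\varphi=(a-1)k+O(k^3)$ and $kL+O(k^3)=j\pi$
for the $j$th one. So $\lambda_n=\pi^2n^{-2}+O(n^{-3})$, the next eigenvalue is asymptotic to
$4\lambda_n$, and the first eigenvector, suitably normalized, tends uniformly to $\phi$. With
$t=t_n(s_n)$ we have $\sqrt n\,e^{-\lambda_nt}\to e^{-s}$. Hence, uniformly in
$\zeta\in[-1,1]^n$,
\begin{equation}\label{heat}
 n^{-1/2}\sum_{x/n\in J}(e^{-t\Lambda}\zeta)_x
 =e^{-s}\Big(\frac1n\sum_x\phi(x/n)\zeta_x\Big)\int_J\phi+o(1).
\end{equation}

Draw $\xi$ from $\mu$. Run the process from $\eta$ and from $\xi$, with the same clocks and the
same new letters. Then $\eta(t)-\xi(t)=\eta^0(t)-\xi^0(t)$, where the superscript means that all
new letters are replaced by $0$.

The vector $\eta^0(t)$ has mean $m(t)=e^{-t\Lambda}\eta$, and its distinct coordinates have
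non-positive covariances. Indeed, these covariances vanish at time $0$, and they solve the
backward equation of two killed exclusion walkers, with the source $-(m_x-m_{x+1})^2$ at
adjacent pairs. So any sum of coordinates of $\eta^0(t)$ has variance at most
$\sum_xm_x(t)\le ne^{-\lambda_nt}=O(\sqrt n)$. The same is true for $\xi^0(t)$, given $\xi$.

By \eqref{cov}, $\frac1n\sum_x\phi(x/n)(\xi_x-\rho_x)$ tends to $0$ in probability. So
\eqref{heat}, with $\zeta=\eta-\xi$, shows that the values of $Y_n(J)$ at $\eta(t)$ and at
$\xi(t)$ differ by $Ae^{-s}\int_J\phi+o(1)$ in probability. Since $\xi(t)$ has law $\mu$,
Lemma~\ref{clt} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $s'<s''$. By Theorem~\ref{chi}, $\mu[f_t^2]$ is bounded for $t\ge t_n(s')$, uniformly in
$n$. As in \eqref{deriv}, its derivative is $-2\mathcal E(f_t)$. So we can choose
$s_n\in[s',s'']$ such that $f=f_{t_n(s_n)}$ satisfies $\mathcal E(f)\le C/n^2$. Starting from
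any subsequence, we may assume that $s_n$ has a limit $s_*$.

Consider $g=\sqrt p/(1+f)$. For any flip or exchange,
\[
 |\nabla g|\le\sqrt p\,|\nabla f|+|\nabla\sqrt p|,\qquad\text{so}\qquad
 \|\nabla g\|^2\le2\mu[(\nabla f)^2]+2\|\nabla\sqrt p\|^2.
\]
Hence both $\sqrt p$ and $g$ satisfy the hypotheses of Lemma~\ref{compact}. Along a subsequence
and under $\nu$, they converge jointly with $Y_n$ to functions of $Y$. Since $p$ is uniformly
integrable, this also holds under $\mu$. In that case $Y$ has law $\Q$, and the limit of $p$ is
almost surely positive. As $1/(1+f)=g/\sqrt p$ and $\mu[f]=1$, it follows that $(f,Y_n)$
converges in law under $\mu$ to some $(\Phi(Y),Y)$.

Now $f$ is bounded in $L^2(\mu)$, so Lemma~\ref{cltt} forces $\Phi=d\Q^{s_*}/d\Q$. The operator
$\Sigma$ is bounded and invertible. By the Cameron-Martin formula, $\Phi(Y)$ has the law of
$\exp(\sigma Z-\sigma^2/2)$, where $\sigma=\sigma(s_*)$ and $Z$ is standard normal. Using the
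$L^2$ bound again, we get
\[
 \tfrac12\,\mu\big[|f-1|\big]\to\erf\big(\sigma(s_*)/\sqrt8\big),\qquad
 \mu[f\log f]\to\sigma(s_*)^2/2.
\]
Both distances are non-increasing in time, and both limits are continuous in $s_*$. Taking for
$[s',s'']$ the intervals $[s-\eps,s]$ and $[s,s+\eps]$, and letting $\eps\to0$, we obtain the
convergence at time $t_n(s)$.

Finally, the largest possible value of $|A|$ is reached by one of the two constant words, and it
equals $\frac{\sqrt2}\pi(1+|1-\rho_--\rho_+|)$. Any sequence of initial words has a subsequence
along which $A$ exists. This gives \eqref{profile}.
\end{proof}

\begin{rem}
If $\Delta=0$, then $\langle\phi,\Sigma^{-1}\phi\rangle=1/\chi$, and we recover the profile of
\cite{GJMM}, now from every initial word. If $\Delta\ne0$, then
$\Sigma\phi=(\chi-\Delta^2/\pi^2)\phi$ is not proportional to $\phi$, so
$\langle\phi,\Sigma^{-1}\phi\rangle>1/\langle\phi,\Sigma\phi\rangle$. Thus the usual lower
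bound, which tests the slowest mode alone, is not sharp out of equilibrium. The optimal test
function is $\Sigma^{-1}\phi$, and it depends on the long-range correlations.
\end{rem}

\section*{Conclusion}

The relation $DE-ED=D+E$ compares the stationary measures of two consecutive sizes word by word.
This comparison replaces the product structure that is available at equilibrium, and it leads to
both the entropy formula and the cutoff profile. We have not obtained the profile when a
reservoir density is $0$ or $1$, because Corollary~\ref{ratio} fails there.

\end{document}
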